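\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{\bf Stability of viscous shock waves of arbitrary strength for compressible Navier--Stokes equations with free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We study the one-dimensional motion of a viscous, heat-conducting perfect gas with a free boundary. For every adiabatic exponent $1<\gamma<3$, and for an explicit range of ratios of heat conduction to viscosity which includes air and the monatomic gases, the viscous shock wave is shown to be asymptotically stable whatever its strength. The same holds on the whole line. The proof is a weighted energy estimate and uses no numerical computation.

\section{Introduction}
In Eulerian coordinates, a viscous and heat-conducting perfect gas obeys
\begin{equation}
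\left\{\begin{aligned}
&\rho_t+(\rho u)_{\tilde x}=0,\\
&(\rho u)_t+(\rho u^2+p)_{\tilde x}=\mu u_{\tilde x\tilde x},\\
&[\rho(e+\tfrac{u^2}2)]_t+[\rho u(e+\tfrac{u^2}2)+pu]_{\tilde x}
=\kappa\theta_{\tilde x\tilde x}+(\mu uu_{\tilde x})_{\tilde x}.
\end{aligned}\right.
\end{equation}
Here $\rho,u,\theta$ are the density, velocity and temperature, $p=R\rho\theta$, $e=R\theta/(\gamma-1)$, and $R,\mu,\kappa>0$, $\gamma>1$ are constants. We measure heat conduction against viscosity by
\[
\nu=\frac{(\gamma-1)\kappa}{R\mu}.
\]

Most stability theorems for viscous shock waves of this system restrict the strength of the wave. Kawashima and Matsumura \cite{KM} treated the Cauchy problem when $(\gamma-1)d$ is small, $d$ being the jump of the specific volume. Huang, Shi and Wang \cite{HSW} treated the free boundary problem below for $1<\gamma\le2$ and small $(\gamma-1)d$, determining the shift in the manner of Matsumura and Mei \cite{MM}. The method of $a$-contraction has since covered non-integrable perturbations, composite waves and other boundary conditions \cite{KVW,HLO,HKLO}, again for weak shocks. In the isentropic case the restriction on the strength has been removed; see \cite{VY,HH}, and \cite{Ch} for the half line.

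Much less is known about large shocks of the full system. Mascia and Zumbrun \cite{MZ} reduced their stability on the line to a spectral condition, which Humpherys, Lyng and Zumbrun \cite{HLZ} checked numerically. Recently Humpherys \cite{Hu} proved this condition for Mach numbers above an unspecified threshold, when $1<\gamma<3$ and $\nu$ lies in an explicit range above $2/3$. Chang, Xu and Zhao \cite{CXZ} proved nonlinear stability on the line for Becker profiles ($\nu=\gamma$) close to one particular strong profile with $\gamma=2$. We know of no earlier proof that covers all strengths for even one pair $(\gamma,\nu)$.

Let the gas occupy $\tilde x>\tilde x(t)$, where the boundary moves with the fluid and is kept at stress $p_0$ and temperature $\theta_-$. In the mass coordinate $x=\int_{\tilde x(t)}^{\tilde x}\rho$, with $v=1/\rho$, the problem is
\begin{equation}\label{NS}
\left\{\begin{aligned}
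&v_t-u_x=0,\qquad u_t+p_x=\mu\Big(\frac{u_x}v\Big)_x, &&x>0,\ t>0,\\
&\Big(e+\frac{u^2}2\Big)_t+(pu)_x=\Big(\kappa\frac{\theta_x}v+\mu\frac{uu_x}v\Big)_x,&&x>0,\ t>0,\\
&\Big(p-\mu\frac{u_x}v\Big)\Big|_{x=0}=p_0,\qquad\theta|_{x=0}=\theta_-,\\
&(v,u,\theta)|_{t=0}=(v_0,u_0,\theta_0)\to(v_+,u_+,\theta_+)&&\text{as }x\to+\infty.
\end{aligned}\right.
\end{equation}
As in \cite{HSW}, the boundary data are those of a single shock.

\medskip
(A1) There are $v_-,u_-$ such that $(v_\pm,u_\pm,\theta_\pm)$ form a 3-shock of speed $s$. That is, with $[\,\cdot\,]$ denoting the jump,
\begin{equation}\label{RH}
s[v]=-[u],\quad s[u]=[p],\quad s[e+\tfrac{u^2}2]=[pu],\quad
\sqrt{\frac{\gamma p_+}{v_+}}<s<\sqrt{\frac{\gamma p_-}{v_-}}.
\end{equation}

(A2) $p_0=p_-:=R\theta_-/v_-$.

\medskip
In short, we prove the following; see Theorem 2.1.

\medskip
{\it If $1<\gamma<3$ and $\nu$ does not exceed an explicit number $\nu_*(\gamma)>\gamma$, then the 3-viscous shock wave is asymptotically stable for \eqref{NS}, with no condition on its strength.}

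\medskip
Several ideas come from Humpherys' analysis \cite{Hu} of the limiting profile of infinite Mach number. He measures the integrated velocity in units of the translation mode and changes the thermal unknown so that the mass perturbation drops out of its equation. He also confines a slope of the profile to an invariant interval, and reduces positivity to two endpoint matrices. A shock of finite strength has positive pressure ahead of it, and the energy must then symmetrize the system at both end states. We show that the change of unknowns works at every strength if the total stress of the profile is taken as the unit. We then give a thermal weight, $w$ in \eqref{coef}, which fits both end states and makes the dissipation positive along the whole profile.

Section 2 contains the statements. In Section 3 we introduce the new unknowns, and in Section 4 we carry out the energy estimates. Local existence is proved in Section 5.

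\medskip
\noindent{\bf Notation:} $\|\cdot\|$ and $\|\cdot\|_l$ are the norms of $L^2(\mathbb R_+)$ and $H^l(\mathbb R_+)$. The positive constants $c,C$ may depend on $R,\gamma,\mu,\kappa$ and the end states, but not on time, on the initial data, or on the numbers $\alpha,\beta$ below.

\section{Preliminaries and Main Result}
We use the following classical result of Gilbarg \cite{Gi}; see also \cite{KM,HLZ}.

\medskip
\noindent{\bf Proposition 2.1.} {\it Under \eqref{RH}, the equations in \eqref{NS} have a smooth travelling wave $(V,U,\Theta)(\xi)$, $\xi=x-st$, with limits $(v_\pm,u_\pm,\theta_\pm)$ as $\xi\to\pm\infty$. It is unique up to translation and satisfies $V_\xi>0$, $\Theta_\xi<0$. It approaches its limits exponentially, together with all its derivatives.}

\medskip
Write $\mathbf u=(v,u,e+u^2/2)$ for the conserved quantities, and $\mathbf u_0$, $\mathbf U$ for their values on the initial data and on the profile. We assume that $\theta_0(0)=\theta_-$ and that, for some $\beta>0$,
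\begin{equation}\label{data}
\mathbf u_0(x)-\mathbf U(x-\beta)=-\partial_x(\widetilde\Phi_0,\widetilde\Psi_0,\widetilde Z_0)(x),
\qquad(\widetilde\Phi_0,\widetilde\Psi_0,\widetilde Z_0)\in H^2(\mathbb R_+).
\end{equation}
The shift is the one found in \cite{HSW} from the conservation of momentum:
\begin{equation}\label{shift}
\alpha=\frac1{u_+-u_-}\Big(\widetilde\Psi_0(0)+\int_{-\infty}^{-\beta}(u_--U)\,d\xi\Big).
\end{equation}
Define
\begin{equation}
\nu_*(\gamma)=\begin{cases}
\big(1+\sqrt{(\gamma-1)/2}\,\big)^2,&1<\gamma\le3/2,\\
3\gamma/2,&3/2\le\gamma\le8/3,\\
4,&8/3\le\gamma<3.
\end{cases}
\end{equation}
We shall assume one of the two conditions
\[
\text{(H1)}\quad\nu\le\nu_*(\gamma),\qquad\qquad
\text{(H2)}\quad\kappa(\theta_--\theta_+)\le R\mu\,\theta_-.
\]
Condition (H1) concerns the gas alone and does not involve the shock.

\medskip
\noindent{\bf Theorem 2.1.} {\it Let $1<\gamma<3$. Assume (A1), (A2), and either (H1) or (H2). There is $\varepsilon_0>0$, depending only on $R,\gamma,\mu,\kappa$ and the end states, with the following property. If $\theta_0(0)=\theta_-$, \eqref{data} holds, and
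\begin{equation}\label{small}
\|(\widetilde\Phi_0,\widetilde\Psi_0,\widetilde Z_0)\|_2+\beta^{1/2}|\widetilde\Psi_0(0)|+\beta^{-1}\le\varepsilon_0,
\end{equation}
then \eqref{NS} has a unique global solution with $v,\theta>0$ and
\begin{gather*}
v-V\in C([0,\infty);H^1)\cap L^2(0,\infty;H^1),\\
(u-U,\theta-\Theta)\in C([0,\infty);H^1)\cap L^2(0,\infty;H^2),
\end{gather*}
where the profile is evaluated at $x-st+\alpha-\beta$. Moreover,
\begin{equation}\label{conv}
\lim_{t\to\infty}\ \sup_{x\ge0}\big|(v,u,\theta)(x,t)-(V,U,\Theta)(x-st+\alpha-\beta)\big|=0.
\end{equation}}

\noindent{\bf Theorem 2.2.} {\it Let $1<\gamma<3$, assume \eqref{RH} and either (H1) or (H2), and consider the equations on the whole line.

(i) If $\mathbf u_0-\mathbf U$ is the derivative of a sufficiently small function in $H^2(\mathbb R)$, then the solution is global, and $(v,u,\theta)(x,t)-(V,U,\Theta)(x-st)\to0$ uniformly in $x$ as $t\to\infty$.

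(ii) The integrated equations, linearized about the profile, have no nonzero solution $\exp(\lambda t)\mathbf a(x-st)$ with $\operatorname{Re}\lambda\ge0$ and $\mathbf a\in H^2(\mathbb R;\mathbb C^3)$.}

\medskip
Remark 1. Condition (H1) holds for all Becker profiles with $1<\gamma<3$. With the values of $\nu$ quoted in \cite{Hu}, it holds for air ($\gamma=7/5$, $\nu\approx1.47$, $\nu_*\approx2.09$) and for monatomic gases ($\gamma=5/3$, $\nu=15/8$, $\nu_*=5/2$). For these gases, shocks of every Mach number are therefore stable.

Remark 2. Condition (H2) allows any $\nu$ and makes the strength condition of \cite{HSW} explicit. Indeed, \eqref{RH} gives $e_--e_+=\frac12(p_-+p_+)d\le p_-d$ with $d=v_+-v_-$. So (H2) holds as soon as $(\gamma-1)d\le R\mu v_-/\kappa$.

Remark 3. The middle term of \eqref{small} is not displayed in \cite{HSW}, but Lemma 3.2 there needs it too. Shifting the profile by $\alpha$ changes the antiderivatives by an amount of order $|\alpha|$ on an interval of length $\beta$; see \eqref{init}.

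Remark 4. One would like to have stability for all $\gamma>1$, all $\nu>0$ and all strengths. We do not prove this: strong shocks with $\nu>\nu_*(\gamma)$, and exponents $\gamma\ge3$, are not covered. The bound $\nu_*$ belongs to the method. For sufficiently strong shocks, the spectral result of \cite{Hu} reaches somewhat larger $\nu$ (about $2.47$ when $\gamma=7/5$).

\section{Reformulation of the Original Problem}
Replacing $(x,t,u,e,p)$ by $(sx/\mu,\,s^2t/\mu,\,u/s,\,e/s^2,\,p/s^2)$, we may assume $s=\mu=1$. Put $\Gamma=\gamma-1\in(0,2)$. The equations become
\begin{equation}\label{NS2}
v_t=u_x,\quad u_t+\sigma_x=0,\quad e_t+\sigma u_x=\nu\Big(\frac{e_x}v\Big)_x,\qquad
\sigma:=\frac{\Gamma e-u_x}v,
\end{equation}
with $\sigma=p_-$ and $e=e_-$ at $x=0$. Let $E$ and $P=\Gamma E/V$ be the internal energy and the pressure of the profile. All profile quantities are evaluated at $\xi=x-t+\alpha-\beta$. For any function $A$ we write
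\[
A':=-\frac{A_x}V .
\]
If $A$ depends on $\xi$ alone, then $A_t=VA'$ and $A'=dA/dy$, where $y=-\int_0^\xi V$. The variable $y$ runs over $\mathbb R$ from the state $+$ to the state $-$.

Let $f=P-U_x/V$ be the total stress of the profile and $q=\nu E'$ its heat flux. The profile equations read
\begin{equation}\label{prof}
U'=-V'=f',\qquad Vf'=Vf-\Gamma E,\qquad q'=E'-ff'.
\end{equation}
By Proposition 2.1, $f'>0$, $q>0$ and $p_+<f<p_-$. From \eqref{prof} we also get
\begin{equation}\label{prof2}
(Vf')'=Vf'-ff'-\Gamma E',\qquad E-q=e_++\tfrac12(f^2-p_+^2).
\end{equation}
Set
\[
k=\frac{f'}f=1-\frac{\Gamma E}{Vf},\qquad r=\frac qE,\qquad m=\frac{\Gamma q}{Vf}=(1-k)r.
\]

\noindent{\bf Lemma 3.1.} {\it Along the profile, $0<k<1$, $0<r<1$ and $q\le Cf'$. If (H1) or (H2) holds, then at every point one of the following is true:
\begin{equation}\label{cases}
\begin{array}{ll}
{\rm(a)}&\nu\le1,\quad r\le2\nu,\quad k\le1;\\
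{\rm(b)}&1\le\nu\le4,\quad\nu k\le1+r/2;\\
{\rm(c)}&\nu\ge4,\quad\nu r\le2,\quad\nu k\le1.
\end{array}
\end{equation}}

\noindent{\bf Proof.} The two expressions for $k$ show that $0<k<1$. By \eqref{prof2}, $E-q\ge e_+$, so $0<r\le1-\theta_+/\theta_-$.

The Lax inequality $\gamma p_+<v_+$ gives $p_+^2<e_+$. Hence $ff'<f^2\le2(E-q)$ by \eqref{prof2}. The bounded function $H=2E-E'$ therefore satisfies
\[
\nu H'=2q-E'+ff'\le H.
\]
So $H\exp(-y/\nu)$ is nonincreasing and tends to $0$ as $y\to+\infty$. Thus $H\ge0$, which means $r\le2\nu$.

Next consider $\omega=m/k=\Gamma q/(Vf')$, which is positive and finite for all $y$. By \eqref{prof} and \eqref{prof2},
\[
\nu\omega'=\omega(\omega+1-\nu)+\nu\frac fV(\omega-\Gamma).
\]
If $\omega<\min\{\nu-1,\Gamma\}$ at some point, then $\omega'\le-c$ from there on, and $\omega$ reaches zero. If $\omega>\max\{\nu-1,\Gamma\}$ at some point, then $\omega'\ge c\omega^2$ from there on, and $\omega$ blows up. Both are impossible, so
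\begin{equation}\label{slope}
\min\{\nu-1,\Gamma\}\,k\le(1-k)r\le\max\{\nu-1,\Gamma\}\,k.
\end{equation}
The upper bound gives $q\le Cf'$.

If $\nu\le1$, we have (a). If $1<\nu\le\gamma$, then \eqref{slope} gives $(\nu-1)k\le1-k$, and (b) holds. If $\nu>\gamma$, then \eqref{slope} gives $k\le r/(r+\Gamma)$. Since
\[
\nu_*(\gamma)=\min\Big\{4,\ \min_{0<r\le1}\Big(1+\frac r2\Big)\Big(1+\frac\Gamma r\Big)\Big\},
\]
(H1) implies (b). Under (H2) we have $\nu r\le\Gamma<2$, hence $\nu k\le1$, and (b) or (c) holds. \hfill$\square$

\medskip
Let $\mathbf z=(\phi,\psi,\vartheta)=(v-V,u-U,e-E)$, and put
\[
g=\sigma-f=\frac{\Gamma\vartheta-f\phi-\psi_x}v,\qquad
h=\nu\frac{e_x}v+q=\frac{\nu\vartheta_x+q\phi}v.
\]
Then \eqref{NS2} takes the form
\begin{equation}\label{pert}
\phi_t=\psi_x,\qquad\psi_t+g_x=0,\qquad\vartheta_t+(f+g)\psi_x+gU_x=h_x.
\end{equation}
The last two equations can also be written as
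\begin{equation}\label{par}
\begin{aligned}
\psi_t-\frac{\psi_{xx}}v&=G_1:=-\Big(\frac{\Gamma\vartheta-f\phi}v\Big)_x-\frac{v_x\psi_x}{v^2},\\
\vartheta_t-\frac{\nu\vartheta_{xx}}v&=G_2:=\Big(\frac{q\phi}v\Big)_x-\frac{\nu v_x\vartheta_x}{v^2}-(f+g)\psi_x-gU_x.
\end{aligned}
\end{equation}
At $x=0$ the boundary conditions give $v_t=p_-(v_--v)$. Solving this equation, we see that they are equivalent to
\begin{equation}\label{bc}
\begin{aligned}
\psi_x(0,t)&=a_1(t):=p_-(v_--v_0(0))\exp(-p_-t)-U_x|_{x=0},\\
\vartheta(0,t)&=a_2(t):=e_--E|_{x=0}.
\end{aligned}
\end{equation}

Define the antiderivatives $(\Phi,\Psi,Z)$ by
\begin{gather}
\Phi_t=-\psi,\qquad\Psi_t=g,\qquad Z_t=gU+(f+g)\psi-h,\label{anti}\\
(\Phi,\Psi,Z)(x,0)=(\widetilde\Phi_0,\widetilde\Psi_0,\widetilde Z_0)(x)
+\int_0^\alpha\big(\mathbf U(x+a-\beta)-\mathbf U(+\infty)\big)\,da.\label{init}
\end{gather}
By \eqref{data} and the conservation laws, $-\partial_x(\Phi,\Psi,Z)=\mathbf u-\mathbf U$. Following \cite{KM}, put $W=Z-U\Psi$, and let $\eta=W'+f'\Psi$. Then
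\begin{equation}\label{rel}
\phi=V\Phi',\qquad\psi=V\Psi',\qquad\vartheta=V\eta-\tfrac12\psi^2,
\end{equation}
and \eqref{anti} becomes
\begin{equation}\label{int}
\left\{\begin{aligned}
\Phi_t&=-V\Psi',\\
\Psi_t&=(V\Psi')'+\Gamma\eta-f\Phi'+F_1,\\
W_t&=\nu(V\eta)'+V(f\Psi'-f'\Psi)-q\Phi'+F_2,
\end{aligned}\right.
\end{equation}
with the nonlinear terms
\[
F_1=-\frac{\Gamma\psi^2+2\phi g}{2V},\qquad F_2=g\psi+\frac{\phi h+\nu\psi\psi_x}V.
\]

Translation in time gives the solution $(\Phi,\Psi,W)=(-f,f,q)$ of the linear part of \eqref{int}. This suggests the unknowns
\[
Y=\frac\Psi f,\qquad S=W-qY.
\]
The linear map $(\Phi,\Psi,Z)\mapsto(\Phi,Y,S)$ and its inverse have smooth coefficients which are bounded with all their derivatives. We also set
\begin{equation}\label{coef}
w=Ef+\frac{Eq}f,\qquad\Lambda=Vf'+\Gamma q,\qquad\zeta=S'+(\nu-1)E'Y'.
\end{equation}
Note that $c\le w\le C$.

\medskip
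\noindent{\bf Lemma 3.2.} {\it With $F_3=F_2-qF_1/f$,
\begin{align}
fY_t&=(VfY')'+\Lambda Y'-ff'Y-f\Phi'+\Gamma S'+F_1,\label{Y}\\
S_t&=\nu(V\zeta)'-Vm\zeta+\big[\Gamma w-VE'(\nu k+m-1)\big]Y'+F_3.\label{S}
\end{align}}

\noindent{\bf Proof.} By \eqref{prof},
\begin{equation}\label{eta}
\eta=S'+qY'+E'Y=\zeta+E'(Y+Y').
\end{equation}
Insert this and $\Psi_t=fY_t+Vf'Y$ in the second equation of \eqref{int}. The coefficient of $Y$ is $(Vf')'+\Gamma E'-Vf'=-ff'$, and we obtain \eqref{Y}.

The third equation of \eqref{int} reads
\[
W_t=\nu\big(V(S'+qY')\big)'+(VqY)'+Vf^2Y'-q\Phi'+F_2.
\]
In $S_t=W_t-qY_t-Vq'Y$, the terms containing $\Phi'$ and the undifferentiated $Y$ cancel. What remains is
\[
S_t=\nu\big(V(S'+qY')\big)'+V(f^2+q)Y'-\frac qf\big[(VfY')'+\Lambda Y'+\Gamma S'\big]+F_3.
\]
We now use
\begin{gather*}
\frac qf(VfY')'=(VqY')'-V(q'-kq)Y',\\
\frac qf\Lambda=V(k+m)q,\qquad\frac{\Gamma q}fS'=Vm\zeta-Vm(q-E')Y'.
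\end{gather*}
This gives $S_t=\nu(V\zeta)'-Vm\zeta+V(f^2+q'+q-2kq-mE')Y'+F_3$. Finally, $V(f^2+q')=\Gamma Ef+VE'$ and $V(q-2kq)=\Gamma Eq/f-\nu kVE'$, which proves \eqref{S}. \hfill$\square$

\medskip
We look for solutions in the class
\[
\mathcal X(t_0,T)=\left\{(\Phi,\Psi,Z)\in C([t_0,T];H^2):\
\begin{array}{l}(\psi,\vartheta)\in L^2(t_0,T;H^2),\\ \inf v>0,\ \inf e>0\end{array}\right\}.
\]

\section{Proof of Theorems 2.1 and 2.2}
The hypotheses of Theorem 2.1 are in force, and we may suppose $\beta\ge1$ and $|\alpha|\le1$. Let
\[
N(T)=\sup_{0\le t\le T}\|(\Phi,\Psi,Z)(t)\|_2,\quad N_0=N(0),\quad
K(t)=\|\phi\|_1^2+\|(\psi,\vartheta)\|_2^2.
\]

\noindent{\bf Proposition 4.1.} (Local Existence) {\it There are $\varepsilon_1,T_0>0$, independent of $t_0\ge0$, $\alpha$ and $\beta$, such that if $\|(\Phi,\Psi,Z)(t_0)\|_2\le\varepsilon_1$ and $e(0,t_0)=e_-$, then the problem has a unique solution in $\mathcal X(t_0,t_0+T_0)$.}

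\medskip
\noindent{\bf Proposition 4.2.} (A Priori Estimates) {\it There are $\varepsilon_2,c_0,C>0$, independent of $T$, such that every solution in $\mathcal X(0,T)$ with $N(T)+\beta^{-1}\le\varepsilon_2$ satisfies
\begin{equation}\label{apriori}
N(T)^2+\int_0^TK\,dt\le C\big(N_0^2+\exp(-c_0\beta)\big).
\end{equation}}

Proposition 4.1 is proved in Section 5. For Proposition 4.2, take $\varepsilon_2\le1$ so small that $c\le v,e\le C$. Then $\|(\Phi,\Psi,Z)\|_2$ is comparable to $\|(\Phi,\Psi,Z)\|+\|\mathbf z\|_1$. Let $c_0\in(0,p_-]$ be smaller than the decay rates in Proposition 2.1, and put
\[
\delta(t)=\exp(-c_0(\beta+t)),\qquad
I=N_0^2+\delta(0)+\big(N(T)+\delta(0)\big)\int_0^TK\,dt.
\]
We begin with the boundary values.

\medskip
\noindent{\bf Lemma 4.3.} {\it At $x=0$ we have $|\Psi|+|g|+|\vartheta|+E'\le C\delta(t)$. Moreover, for $i=1,2$,
\[
|a_i|+|da_i/dt|\le C\big(N_0+\delta(0)\big)\exp(-c_0t).
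\]}

\noindent{\bf Proof.} At $x=0$ we have $\Psi_t=g=p_--f=u_--U$. By \eqref{init} and \eqref{shift},
\begin{align*}
\Psi(0,t)&=\widetilde\Psi_0(0)+\int_{-\beta}^{\alpha-\beta}(U-u_+)\,d\xi+\int_{\alpha-\beta-t}^{\alpha-\beta}(u_--U)\,d\xi\\
&=-\int_{-\infty}^{\alpha-\beta-t}(u_--U)\,d\xi.
\end{align*}
All the bounds now follow from Proposition 2.1, from \eqref{bc}, and from $|v_0(0)-v_-|\le C(N_0+\delta(0))$. \hfill$\square$

\medskip
The next lemma takes the place of the smallness of the shock. For real $X,M$ define
\begin{gather*}
b=1-\nu k+kr,\qquad j=1+r-\nu k,\qquad L=(\nu-1)X+(r-b)M,\\
Q_0=X^2+krXM+\frac r2M^2,\qquad Q_1=X^2+bXM+\frac j2M^2-\frac r{4\nu}L^2.
\end{gather*}

\noindent{\bf Lemma 4.4.} {\it Let $0\le k\le1$ and $0<r\le1$. Then $Q_0\ge X^2/2$, and $Q_1\ge0$ in each of the cases \eqref{cases}.}

\medskip
\noindent{\bf Proof.} The first claim follows from $k^2r^2\le r$.

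The quantities $b,j,L$ are affine in $k$, so $Q_1$ is a concave function of $k\in\mathbb R$. It is therefore enough to check $k=0$ and the upper endpoint, which is $1$ in case (a), $(1+r/2)/\nu$ in case (b), and $1/\nu$ in case (c). In all three cases the coefficient $1-r(\nu-1)^2/(4\nu)$ of $X^2$ is positive. Hence $Q_1\ge0$ whenever its determinant is nonnegative. This determinant, multiplied by $4\nu$, is
\[
\Delta=j\Big(2\nu-\frac r2(\nu-1)^2\Big)-\nu b^2-r(r-b)(r-\nu b).
\]

{\it The endpoint $k=0$.} Here $b=1$, $j=1+r$, and
\[
\Delta=\nu+r(1+r)\Big(\nu-\frac{(\nu-1)^2}2\Big)+r^2(1-r).
\]
In case (a), $\Delta\ge\nu-\nu(1+2\nu)(1-\nu)^2=\nu^3(3-2\nu)>0$. In case (b) the large bracket is at least $-1/2$, so $\Delta\ge\nu-1\ge0$. In case (c) it is at least $-\nu(\nu-2)/2$, while $r(1+r)\le2(\nu+2)/\nu^2$, so $\Delta\ge4/\nu$.

{\it Case (a), $k=1$.} Here $b=j=1-\nu+r\le2$ and $L=(\nu-1)(X+M)$, so
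\[
Q_1=\Big(1-\frac b2\Big)X^2+\Big(\frac b2-\frac{r(1-\nu)^2}{4\nu}\Big)(X+M)^2.
\]
Both coefficients are nonnegative, the second because $r\le2\nu$.

{\it Case (b), $\nu k=1+r/2$.} Here $j=r/2$ and $b=r(2+r-\nu)/(2\nu)$. Therefore
\begin{align*}
\frac{4\nu\Delta}{r^2}&=\frac{4\nu^2}r-\nu(\nu-1)^2-(2+r-\nu)^2-r(\nu-r)(3\nu-2-r)\\
&\ge\frac{4\nu^2}r-\nu(\nu-1)^2-(2+r-\nu)^2-(\nu-r)(3\nu-2-r).
\end{align*}
The $r$-derivative of the last expression is $-4\nu^2/r^2+6\nu-6-4r<0$. Its value at $r=1$ is $(\nu-1)(4-\nu)(\nu+3)\ge0$. Thus $\Delta\ge0$.

{\it Case (c), $\nu k=1$.} Here $j=r$ and $b=r/\nu$, so
\[
\Delta=r\Big(2\nu-\frac r2(\nu-1)^2-\frac r\nu\Big)\ge r(\nu-1)>0.
\]
This covers all the endpoints. \hfill$\square$

\medskip
\noindent{\bf Lemma 4.5.} {\it We have
\begin{equation}\label{basic}
\sup_{[0,T]}\|(\Phi,\Psi,Z)\|^2+\int_0^T\big(\|(\psi,\vartheta)\|^2+\|\sqrt{f'}\,\Psi\|^2\big)dt\le CI.
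\end{equation}}

\noindent{\bf Proof.} Multiply the first equation of \eqref{int} by $\Phi/V$ and \eqref{Y} by $Y$, and add. Since $(Vf)_t=V(Vf)'$ and $\Lambda'=(Vf)'-\Gamma ff'$, we get
\begin{equation}\label{mech}
\begin{aligned}
&\frac1{2V}(\Phi^2+VfY^2)_t+VfY'^2+\frac{3-\gamma}2ff'Y^2+\Gamma SY'\\
&\qquad=\Big(VfYY'+\frac\Lambda2Y^2-\Phi\Psi+\Gamma SY\Big)'+YF_1.
\end{aligned}
\end{equation}
Now put
\[
M=\frac Sw,\qquad X=\nu M'+mM,
\]
and multiply \eqref{S} by $M$. Since $(V/w)_t=-V(f'w+Vw')/w^2$ and $\nu k+m-1=r-b$,
\begin{equation}\label{therm}
\begin{aligned}
&\frac1{2V}\Big(\frac{VS^2}w\Big)_t+V\zeta X+\frac{f'w+Vw'}2M^2+VE'(r-b)MY'-\Gamma SY'\\
&\qquad=(\nu V\zeta M)'+MF_3.
\end{aligned}
\end{equation}
The terms $\Gamma SY'$ cancel in the sum of \eqref{mech} and \eqref{therm}. Hence
\begin{equation}\label{id}
\frac12\Big(\Phi^2+VfY^2+\frac{VS^2}w\Big)_t+V\mathcal D+\mathcal G_x=V(YF_1+MF_3),
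\end{equation}
where
\begin{align*}
\mathcal G&=VfYY'+\tfrac12\Lambda Y^2-\Phi\Psi+\Gamma SY+\nu V\zeta M,\\
\mathcal D&=VfY'^2+VE'LY'+\frac{3-\gamma}2ff'Y^2+\frac{f'w}2M^2+V\Big(S'X+\frac{w'}2M^2\Big).
\end{align*}

By \eqref{prof}, the weight satisfies
\[
\nu w'=Ef\,r+\frac{Eq}f\,j.
\]
Also $\nu S'=wX+(\nu w'-mw)M$, $r-m=kr$ and $j-m=b$. It follows that
\[
\nu\Big(S'X+\frac{w'}2M^2\Big)=Ef\,Q_0+\frac{Eq}f\Big(Q_1+\frac r{4\nu}L^2\Big).
\]
Since $Eqr=\nu^2E'^2$, the term with $L^2$ completes a square:
\begin{equation}\label{D}
\mathcal D=Vf\Big(Y'+\frac{E'L}{2f}\Big)^2+\frac{3-\gamma}2ff'Y^2+\frac{f'w}2M^2
+\frac{VE}\nu\Big(fQ_0+\frac qfQ_1\Big).
\end{equation}
By Lemmas 3.1 and 4.4, every term is nonnegative and $X^2+f'(Y^2+M^2)\le C\mathcal D$. The bound $q\le Cf'$ gives $E'+m+|w'|\le Cf'$. Thus $(E'L)^2$ and $S'^2$ are at most $C\mathcal D$, and then so is $Y'^2$. We conclude that
\begin{equation}\label{coer}
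\mathcal D\ge c\big(Y'^2+S'^2+f'Y^2+f'S^2\big).
\end{equation}
By \eqref{rel} and \eqref{eta}, this implies $\mathcal D\ge c(\psi^2+\vartheta^2+f'\Psi^2)$.

It remains to bound the other terms of \eqref{id}. Since $|F_i|\le C|\mathbf z|(|\mathbf z|+|\psi_x|+|\vartheta_x|)$, the $x$-integral of the right side is at most $CN(T)K$. At $x=0$, the first four terms of $\mathcal G$ contain a factor $Y$ or $\Psi$, so they are $O(\delta)$ by Lemma 4.3. For the last term we use $V\zeta=\vartheta+\frac12\psi^2-VE'(Y+Y')$. Altogether,
\[
|\mathcal G(0,t)|\le C\delta+CN(T)\psi(0,t)^2\le C\delta+CN(T)K.
\]
Integrating \eqref{id} over $\mathbb R_+\times[0,t]$ proves \eqref{basic}. \hfill$\square$

\medskip
The remaining estimates are of standard type (compare \cite{KM,HSW}). In each of them the linear error terms have already been bounded, so the strength of the shock plays no role.

\medskip
\noindent{\bf Lemma 4.6.} {\it We have $\displaystyle\sup_{[0,T]}\|\mathbf z\|_1^2+\int_0^TK\,dt\le CI$.}

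\medskip
\noindent{\bf Proof.} {\it Step 1.} The definition of $g$ can be written as
\[
V\Psi_t+\phi_t+f\phi=\Gamma\vartheta-\phi g.
\]
Multiplying by $\phi$, we find
\[
\Big(\frac{\phi^2}2+V\Psi\phi\Big)_t+f\phi^2
=(V\Psi\psi)_x+V\psi^2-V_x\Psi(\phi+\psi)+\Gamma\vartheta\phi-g\phi^2.
\]
Here $f\ge p_+$ and $V_x=Vf'$. The boundary term is $O(\delta)$, and the integral of the last term is at most $CN(T)K$. Young's inequality and \eqref{basic} give
\[
\sup\|\phi\|^2+\int_0^T\|\mathbf z\|^2dt\le CI.
\]

{\it Step 2.} From \eqref{pert},
\[
\tfrac12(\psi^2+\vartheta^2)_t+(g\psi-h\vartheta)_x-g\psi_x+h\vartheta_x
=-\vartheta\big((f+g)\psi_x+gU_x\big).
\]
We have $-g\psi_x+h\vartheta_x\ge c(\psi_x^2+\vartheta_x^2)-C|\mathbf z|^2$. The right side is at most $C|\mathbf z|(|\mathbf z|+|\psi_x|)+CN(T)\psi_x^2$. By Lemma 4.3, the boundary term is at most $C\delta K^{1/2}\le C\delta(1+K)$. Hence
\[
\sup\|(\psi,\vartheta)\|^2+\int_0^T\|(\psi_x,\vartheta_x)\|^2dt\le CI.
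\]

{\it Step 3.} Let $\chi=(\log(v/V))_x-\psi$, so that $\phi_x=v(\chi+\psi)+V_x\phi/V$. By \eqref{NS2}, $\chi_t=(p-P)_x$. Differentiating $p=P(1+\vartheta/E)V/v$, we obtain
\[
|\chi_t+p\chi|\le C(|\vartheta_x|+|\mathbf z|).
\]
Since $p\ge c$, multiplication by $\chi$ yields
\[
\sup\|\phi_x\|^2+\int_0^T\|\phi_x\|^2dt\le CI.
\]

{\it Step 4.} The functions $\hat\psi=\psi+a_1\exp(-x)$ and $\hat\vartheta=\vartheta-a_2\exp(-x)$ satisfy $\hat\psi_x=\hat\vartheta=0$ at $x=0$. They solve \eqref{par} with additional sources, whose squared $L^2_{x,t}$ norms are at most $CI$ by Lemma 4.3. Moreover,
\[
\|G_i\|^2\le C\|\mathbf z\|_1^2+C\|\mathbf z_x\|^2\|(\psi_x,\vartheta_x)\|_{L^\infty}^2
\le C\|\mathbf z\|_1^2+CN(T)^2K,
\]
so $\int_0^T\|G_i\|^2dt\le CI$ by Steps 1--3. Multiply the two equations by $-\hat\psi_{xx}$ and $-\hat\vartheta_{xx}$. No boundary terms arise, and we get
\[
\sup\|(\psi_x,\vartheta_x)\|^2+\int_0^T\|(\psi_{xx},\vartheta_{xx})\|^2dt\le CI.
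\]
Adding the four estimates proves the lemma. \hfill$\square$

\medskip
Lemmas 4.5 and 4.6 give $N(T)^2+\int_0^TK\,dt\le CI$. For small $\varepsilon_2$, the last term of $I$ is absorbed by the left side. This proves Proposition 4.2.

\medskip
\noindent{\bf Proof of Theorem 2.1.} By \eqref{shift}, $|\alpha|\le C(|\widetilde\Psi_0(0)|+\exp(-c_0\beta))$. The integral in \eqref{init} has $H^2$ norm at most $C\beta^{1/2}|\alpha|$. So \eqref{small} gives $N_0\le C\varepsilon_0$. Choose $\varepsilon_0\le\frac14\varepsilon_2$ so small that $N_0$ and the square root of the right side of \eqref{apriori} are both less than $\frac14\min\{\varepsilon_1,\varepsilon_2\}$. Propositions 4.1 and 4.2 and the continuity of $N(T)$ then give a unique global solution, which satisfies \eqref{apriori} for all $T$.

By \eqref{pert} and \eqref{par}, $\|\mathbf z_t\|^2\le CK$. Thus $\|\mathbf z\|^2$ and its time derivative are integrable on $(0,\infty)$, and $\|\mathbf z(t)\|\to0$. Since $\|\mathbf z\|_{L^\infty}^2\le2\|\mathbf z\|\|\mathbf z_x\|$, we obtain \eqref{conv}. \hfill$\square$

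\medskip
\noindent{\bf Proof of Theorem 2.2.} For (i), take $\alpha=\beta=0$ and repeat this section and the next on $\mathbb R$. There are no boundary terms, so $\delta,a_1,a_2$ are replaced by zero and no condition on $\beta$ is needed.

For (ii), the linearized system is equivalent to \eqref{int} with $F_1=F_2=0$. Apply \eqref{id} and \eqref{coer} to the real and imaginary parts of the solution, add, and integrate over $\mathbb R$:
\[
\operatorname{Re}\lambda\int\Big(|\Phi|^2+Vf|Y|^2+\frac{V|S|^2}w\Big)dx
+c\int f'(|Y|^2+|S|^2)\,dx\le0.
\]
Hence $Y=S=0$. Then \eqref{Y} gives $\Phi'=0$, and $\Phi=0$ because $\Phi\in L^2$. \hfill$\square$

\section{The Local Existence}
We prove Proposition 4.1 by a contraction argument. All bounds below are uniform in the position of the profile, so we may take $t_0=0$. Choose $\varepsilon_1\le1$ such that $c\le v_0,e_0\le C$. For $T_0\le1$ let
\[
\mathbb E=C([0,T_0];H^1)\cap L^2(0,T_0;H^2)\cap H^1(0,T_0;L^2).
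\]
Given $(\psi,\vartheta)\in\mathbb E$, put $\phi=\phi(\cdot,0)+\int_0^t\psi_x$ and $v=V+\phi$. Let $(\psi^*,\vartheta^*)$ solve
\begin{equation}\label{iter}
\begin{aligned}
\psi^*_t-\frac{\psi^*_{xx}}{v_0}&=G_1+\Big(\frac1v-\frac1{v_0}\Big)\psi_{xx},\\
\vartheta^*_t-\frac{\nu\vartheta^*_{xx}}{v_0}&=G_2+\nu\Big(\frac1v-\frac1{v_0}\Big)\vartheta_{xx},
\end{aligned}
\end{equation}
with the prescribed initial values and the boundary values \eqref{bc}.

The boundary values are removed as in Step 4 of Lemma 4.6. With the Neumann or the Dirichlet condition, $-v_0^{-1}\partial_x^2$ is self-adjoint and nonnegative in $L^2(v_0\,dx)$. Its form domain is $H^1$ or $H^1_0$, respectively, and contains the modified initial value because $e(0,0)=e_-$. So for right sides $\mathcal F\in L^2_{x,t}$ the linear problem has a unique solution, and
\[
\|(\psi^*,\vartheta^*)\|_{\mathbb E}\le C_1\big(1+\|\mathcal F\|_{L^2_{x,t}}\big),
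\]
with $C_1$ independent of $T_0$. The difference of two solutions with the same initial and boundary values obeys this bound without the term $1$.

On any fixed ball of $\mathbb E$, the Cauchy--Schwarz and Sobolev inequalities give
\[
\|v-v_0\|_{L^\infty_tH^1}\le CT_0^{1/2},\qquad
\|(\psi_x,\vartheta_x)\|_{L^2_tL^\infty}\le CT_0^{1/4}\|(\psi,\vartheta)\|_{\mathbb E}.
\]
Moreover, $\psi\mapsto\phi$ is Lipschitz from $\mathbb E$ to $L^\infty_tH^1$ with constant $CT_0^{1/2}$. Each $G_i$ is a sum of terms linear in $(\mathbf z,\mathbf z_x)$ and of products of a component of $\mathbf z_x$ with $\psi_x$ or $\vartheta_x$. The coefficients are smooth functions of $\mathbf z$ and the profile. Hence, on such a ball and for small $T_0$, the right side of \eqref{iter} has norm and Lipschitz constant $O(T_0^{1/4})$ as a map into $L^2_{x,t}$.

For small $T_0$, the map $(\psi,\vartheta)\mapsto(\psi^*,\vartheta^*)$ is therefore a contraction of the ball of radius $2C_1$. Its fixed point solves \eqref{pert} and \eqref{bc}. The same Lipschitz bound, applied on successive short intervals, gives uniqueness. Interpolation yields $|e-e_0|\le CT_0^{1/4}$, so $e$ stays positive, as does $v$. Finally, \eqref{anti} shows that $(\Phi,\Psi,Z)\in C([0,T_0];L^2)$, and its $x$-derivative $\mathbf U-\mathbf u$ lies in $C([0,T_0];H^1)$. The solution thus belongs to $\mathcal X(0,T_0)$, and Proposition 4.1 is proved.

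\end{document}
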